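\documentclass{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\co}{\mathrm{const}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\lambda}
\begin{document}
\title{Nonpositive curvature on Dehn fillings along slopes longer
than six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\par The $2\pi$ theorem of Gromov and Thurston (see [B-H]) puts a
negatively curved metric on any Dehn filling of a cusped hyperbolic
three-manifold along slopes longer than $2\pi.$ Agol [A] and Lackenby
[L] found that its main topological consequences already hold for
slopes longer than $6.$ Their arguments do not produce a metric; in
that range one is obtained from geometrization. The $2\pi$
construction extends to all dimensions and gives nonpositively curved
fillings, see Schroeder [S], Anderson [An], and Fujiwara and Manning
[F-M]. The proofs of the $6$ theorem, on the other hand, are arguments
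about surfaces, and it takes three-dimensional topology to pass from
surfaces to asphericity. This leaves the question whether the $6$
theorem holds in dimensions $n\ge4.$ As far as we know, not even the
asphericity of the fillings has been established there for any
constant below $2\pi.$

\par We answer the question affirmatively, with the full geometric
conclusion: in every dimension, slopes longer than $6$ give
nonpositively curved fillings. The starting point is the least area
disk computation of Perelman [P,1.2], which goes back to Hamilton
[H,\S 11]. It leads to a linear differential inequality for one
function on the cusped manifold, and we solve that inequality using
the Dedekind eta function. The role of the density $3/\pi$ of the
densest horocycle packing [B] is taken from [A], and the final
closing of the cusps is the usual one.

\section{Enlarging and filling the cusps}

\par Throughout, $(N,g)$ is a complete noncompact hyperbolic manifold
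of finite volume and dimension $n\ge3.$ For each end we fix a cusp
neighborhood
$$C_i=\{y\ge1\}\times T_i,\qquad g=y^{-2}(dy^2+h_i),$$
where $(T_i,h_i)$ is a closed flat manifold. The interiors of the
$C_i$ are assumed to be embedded and pairwise disjoint. If $T_i$ is a
torus, a slope is a primitive element of $\pi_1(T_i),$ and its length
is the $h_i$-length of a closed geodesic representing it. Filling
along the slope means replacing the end by
$\mathbb{D}^2\times\mathbb{T}^{n-2}$ so that the slope bounds the disk
factor. The torus $\{0\}\times\mathbb{T}^{n-2}$ is called the core.

\par {\bf 1.1 Theorem.} {\it (a) For every $c\in(0,\pi/3)$ there is a
complete metric of negative sectional curvature on $N,$ in which the
$i$-th end has a neighborhood isometric to the hyperbolic cusp
$\{y\ge1\}\times T_i$ with the metric $y^{-2}(dy^2+c^2h_i).$ The
isometry preserves the projection to $T_i.$

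(b) Let $M$ be obtained by filling some or all of the toral cusps of
$N$ along slopes of length greater than $6.$ Then $M$ has a complete
metric of nonpositive sectional curvature, in which the cores are flat
and totally geodesic, and all planes not tangent to a core have
negative curvature. In particular, the universal cover of $M$ is
diffeomorphic to $\mathbb{R}^n$ and the cores are $\pi_1$-injective.}

\par {\bf 1.2} We first explain which inequality has to be solved. For
a function $W$ and a tangent two-plane $P,$ let $\tr_P\nabla^2W$ be
the trace of the hessian on $P,$ and let $K(P)$ be the sectional
curvature. Take a smoothly immersed minimal disk $D$ and move its
boundary by the curve shortening flow. In [P] the metric moves at the
same time by the Ricci flow. Here we let it move by the gradient flow
of $W,$ that is, with velocity $2\nabla^2W.$ The area of $D$ then
changes at the rate
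$$\int_D\tr_{TD}\nabla^2W-\int_{\partial D}k_g\ \le\
-2\pi+\int_D\bigl(K(TD)+\tr_{TD}\nabla^2W\bigr),$$
by the Gauss equation and the Gauss-Bonnet theorem. So the area falls
at a rate of at least $2\pi$ as soon as
\begin{equation}
K(P)+\tr_P\nabla^2W<0\quad\mbox{for all }P.
\end{equation}
In [P] an estimate of this kind is applied to whole families of loops,
to show that a homotopically nontrivial family cannot survive. In our
situation there is a shortcut. Seen from the fixed metric, the
boundary moves with normal velocity $H+(\nabla W)^\perp,$ where $H$ is
its curvature vector. This velocity is a positive multiple of the
curvature vector in the metric $\tilde g=e^{-2W}g,$ and the standard
formula for a conformal change reads
\begin{equation}
\tilde K(P)=e^{2W}\bigl(K(P)+\tr_P\nabla^2W-|\nabla W|^2
+|dW|_P|^2\bigr).
\end{equation}
Hence (1) implies that $\tilde g$ is negatively curved. This pointwise
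form of the disk estimate is the only one used below. We work with (1)
rather than with $\tilde K<0$ because (1) is affine in $W,$ and so
behaves well under cutoffs and mollification.

\par {\bf 1.3 Lemma.} {\it For every $\delta\in(0,1)$ there is a
smooth function $W$ on $N$ such that $\tr_P\nabla^2W<1$ for all
two-planes $P,$ and
$$W=(1-\delta)\Bigl(\frac{\pi}{3}y-\log y\Bigr)$$
in each cusp for all sufficiently large $y.$}

\par The proof occupies \S 2 and \S 3; its plan is as follows. The
function $y-\log y$ satisfies $\tr_P\nabla^2\le1$ in a cusp, and it
has its minimum at $y=1,$ so it can be continued by a constant. This
would recover the $2\pi$ theorem. The minimum of
$\frac{\pi}{3}y-\log y$ lies outside the cusp, so here neighboring
horoballs have to be taken into account. On the modular surface there
is an exact solution of $\triangle\Phi=1$ with this growth, namely
$\Phi=-\log(y|\eta|^4).$ We express it through the distances to the
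two nearest horodisks, and use the same expression for an arbitrary
horoball packing of $\mathbb{H}^n.$ A convexity property of this
expression handles the additional dimensions. The sign of its mixed
derivative handles horoballs that do not touch. Finally, a third
horoball never comes close enough to interfere.

\par {\bf 1.4} {\it Proof of theorem 1.1(a).} We shall use an
elementary fact. Suppose that smooth functions with positive second
derivative are given near two points $a<b,$ and that the slope of the
chord is strictly larger than the derivative at $a$ and strictly
smaller than the derivative at $b.$ Then the two germs extend to a
smooth function on $[a,b]$ with positive second derivative. (Join the
derivatives by an increasing function with the required integral.)

\par Choose $\delta$ so that $c'=(1-\delta)\pi/3>c,$ and take $W$ from
the lemma. Since $K=-1,$ inequality (1) holds, and
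$\tilde g=e^{-2W}g$ is negatively curved. Far out in the $i$-th cusp
$$\tilde g=f^2(dy^2+h_i)=dr^2+f^2h_i,\qquad
f=e^{-c'y}y^{-\delta},\quad dr=-f\,dy,$$
and therefore $f_r=c'+\delta/y>c'$ and $f_{rr}>0.$ Fix a level
$r=r_1$ inside this region, the same for all cusps. Choose $\kappa$
with $c/\kappa<f(r_1),$ and define $r_2<r_1$ by
$$f(r_1)-c/\kappa=c'(r_1-r_2).$$
By the fact above there is a smooth function $\hat f$ on
$(-\infty,r_1]$ with $\hat f''>0,$ which equals $f$ near $r_1$ and
equals $\frac{c}{\kappa}e^{\kappa(r-r_2)}$ on a neighborhood of
$(-\infty,r_2].$ It is positive and increasing. Replace the part
$r\le r_1$ of each end by $dr^2+\hat f^2h_i.$ The curvature operator
of this metric has eigenvalues $-\hat f''/\hat f$ and
$-(\hat f'/\hat f)^2,$ so the sectional curvatures remain negative.
Now multiply the whole metric by $\kappa^2.$ In the variable
$\rho=\kappa(r-r_2)$ the part $r\le r_2$ becomes
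$d\rho^2+e^{2\rho}c^2h_i,\ \rho\le0,$ which is the required cusp.

\par {\bf 1.5} {\it Proof of theorem 1.1(b).} Choose $c<\pi/3$ so that
$c\ell>2\pi$ for the length $\ell$ of each filling slope, and take the
metric of 1.4. Consider a cusp to be filled, and put $L=c\ell.$ On the
cover of $T_i$ corresponding to the slope we have
$c^2h_i=L^2d\theta^2+|dx|^2,$ where $\theta\in\mathbb{R}/\mathbb{Z}$
and $x\in\mathbb{R}^{n-2}.$ Pick $\rho_0<0$ with
$1<|\rho_0|<L/2\pi.$ There are smooth functions $\varphi,\psi$ on
$[\rho_0,0],$ with positive second derivatives for $\rho>\rho_0,$ such
that
$$\varphi=2\pi\sinh(\rho-\rho_0),\quad
\psi=\tfrac12\cosh(\rho-\rho_0)\quad\mbox{near }\rho_0,$$
$$\varphi=Le^\rho,\quad\psi=e^\rho\quad\mbox{near }0.$$
Indeed, the slopes of the two chords lie in $(2\pi,L)$ and in $(0,1)$
respectively, so the fact from 1.4 applies with $a$ slightly larger
than $\rho_0.$ The metric
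$d\rho^2+\varphi^2d\theta^2+\psi^2|dx|^2$ is smooth on
$\mathbb{D}^2\times\mathbb{R}^{n-2}$ and invariant under translations
in $\theta$ and $x.$ The slope is primitive, so the deck group acts on
the $x$-factor as a lattice. The metric therefore descends to the
filling piece, and it fits the metric of $N$ at $\rho=0.$

\par The curvature operator is diagonal on the coordinate planes, with
eigenvalues
$$-\frac{\varphi''}{\varphi},\qquad-\frac{\psi''}{\psi},\qquad
-\frac{\varphi'\psi'}{\varphi\psi},\qquad
-\Bigl(\frac{\psi'}{\psi}\Bigr)^2.$$
The last one belongs to planes in the $x$-directions and vanishes only
at the core. The others are negative, and equal $-1$ near the core.
The core is the fixed set of the rotations in $\theta,$ so it is
totally geodesic, and it is clearly flat. The last sentence of the
theorem follows from the Cartan-Hadamard theorem.

\par {\bf 1.6} {\it Remarks.} Part (a) lowers $2\pi$ to $6$ in any
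filling construction that changes the metric only inside the cusps. An
example is [F-M], where the translates of a totally geodesic subtorus
of each $T_i$ are collapsed to points. There the quotient is given a
locally $\mathrm{CAT}(0)$ metric, provided that all closed geodesics
in the subtori are longer than $2\pi.$ By (a), it is enough that they
be longer than $6.$

\par For $n=3$ the constants $6$ and $\pi/3$ in the theorem are
optimal, since Agol [A] gives an exceptional filling with slope length
exactly $6.$ We do not know whether $6$ is optimal in (b) when
$n\ge4.$ The constant in lemma 1.3, however, is optimal in every
dimension. To see this, take the primitive integer solutions of
$ab=|p|^2$ with $a,b\ge0,\ p\in\mathbb{Z}^{n-1}.$ The horoballs
$b(|x|^2+y^2)-2p\cdot x+a\le y$ have disjoint interiors, because
$ab'+a'b-2p\cdot p'$ is a positive integer for distinct solutions. Let
$N$ be the quotient of $\mathbb{H}^n$ by a torsion-free subgroup of
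finite index in the integral isometry group of the form $ab-|p|^2.$
The vertical plane over the first axis gives a totally geodesic
immersion into $N$ of a finite cover of the modular surface, whose
cusps are cut out by the Ford disks. Its area is $\pi/3$ times the
total length of the horocycles $y=1.$ Integrating
$\tr_P\nabla^2W\le1$ over this surface shows that $dW/dy$ cannot tend
to a common limit greater than $\pi/3$ in the cusps.

\section{Preliminaries on horoballs and the eta function}

\par {\bf 2.1} For a horoball $B\subset\mathbb{H}^n$ let $u_B$ be the
exponential of the signed distance to $\partial B,$ so that
$B=\{u_B\le1\}.$ Then
\begin{equation}
|\nabla u_B|=u_B,\qquad\nabla^2u_B=u_B\,g.
\end{equation}
If $B,B'$ have disjoint interiors, then in a suitable upper half-space
model $u=u_B$ and $v=u_{B'}$ are given by $u=1/y$ and
$v=\la(|x|^2+y^2)/y,$ with a constant $\la\ge1.$ The horoballs touch
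exactly when $\la=1.$ A direct computation gives
\begin{equation}
\langle\nabla u,\nabla v\rangle=uv-2\la,\qquad
\sin^2\frac{\vartheta}{2}=\frac{\la}{uv}\ge\frac{1}{uv},
\end{equation}
where $\vartheta$ is the angle between the two gradients. In
particular $uv\ge1.$

\par {\bf 2.2} Put
$$V(u)=\frac1u+\frac u4,\qquad u_*=\frac{2}{\sqrt3}.$$
Note that $V(u)>u$ exactly when $u<u_*,$ and that $V(u_*)=u_*.$ We
claim the following.

\par {\it If three horoballs have disjoint interiors, and their
functions take the values $u_1\le u_2\le u_3$ at some point, then
$u_3\ge V(u_1).$}

\par Suppose that $u_3<V=V(u_1).$ Then $u_1<u_*,$ so $u_1=2\tan\beta$
with $\beta<\pi/6,$ and $u_1V=1/\cos^2\beta.$ By (4), the second and
third gradients make angles greater than $\pi-2\beta$ with the first.
So they make angles less than $2\beta$ with its opposite, and the angle
$\vartheta$ between them is less than $4\beta.$ Hence
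$\sin\frac{\vartheta}{2}<\sin2\beta=1/V.$ But (4) gives
$\sin^2\frac{\vartheta}{2}\ge1/(u_2u_3)>1/V^2,$ a contradiction.

\par {\bf 2.3} Let $z=x+iy$ range over the upper half-plane, and let
$\eta(z)=e^{\pi iz/12}\prod_{k\ge1}(1-e^{2\pi ikz}).$ It is classical
[Ap, Ch.\,3] that $y|\eta(z)|^4$ is invariant under
$SL_2(\mathbb{Z}).$ Thus the function
\begin{equation}
\Phi=-\log(y|\eta|^4)=\frac{\pi}{3}y-\log y
+4\sum_{k\ge1}b_ke^{-2\pi ky}\cos2\pi kx,\qquad
b_k=\sum_{d|k}\frac1d,
\end{equation}
is invariant under $SL_2(\mathbb{Z})$ and under $x\mapsto-x,$ and
$\triangle\Phi=y^2(\Phi_{xx}+\Phi_{yy})=1.$ The series shows that
$\Phi_x=0$ on the line $x=\frac12.$ Also $d\Phi=0$ at the point
$\omega=\frac12+i\frac{\sqrt3}{2},$ which is fixed by a rotation of
order three in the modular group.

\par Being even in $x,$ $\Phi$ is a smooth function of $s=x^2$ and
$y.$ So we can define a smooth function $w$ on $\{u>0,\ uv\ge1\}$ by
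$$w(u,v)=\Phi,\qquad u=\frac1y,\quad v=\frac{x^2+y^2}{y};
\qquad\mbox{that is,}\quad y=\frac1u,\quad s=vy-y^2.$$
The map $z\mapsto1/\bar z$ preserves $\Phi$ and exchanges $u$ with
$v,$ so $w(u,v)=w(v,u).$ By (3), and by (4) with $\la=1,$ the equation
$\triangle\Phi=1$ becomes
\begin{equation}
u^2w_{uu}+2(uv-2)w_{uv}+v^2w_{vv}+2(uw_u+vw_v)=1.
\end{equation}
The half $\{0\le x\le\frac12,\ |z|\ge1\}$ of the usual fundamental
domain corresponds to
$$\Omega=\{uv\ge1,\ u\le v\le V(u)\}.$$
Its side $x=\frac12$ corresponds to $v=V(u),$ and $\omega$ corresponds
to $(u_*,u_*).$

\par {\bf 2.4} The property of the eta function on which everything
depends is this.

\par {\it At every point of $\Omega$ the matrix of second derivatives
of $w$ is positive definite, and $w_{uv}\ge0.$}

\par To prove it, put $X=2\pi x,\ Y=2\pi y,\ S=X^2,\ q=e^{-Y}.$ On
$\Omega$ we have
$$0\le X\le\pi,\qquad X^2+Y^2\ge4\pi^2,\qquad Y\ge\pi\sqrt3,\qquad
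q<\frac{1}{230}.$$
Along a straight line in the $(u,v)$-plane, the relations $y=1/u$ and
$s=vy-y^2$ give $Y''=2Y'^2/Y$ and $S''=2S'Y'/Y-2Y'^2.$ Therefore
$w''=a_{11}S'^2+2a_{12}S'Y'+a_{22}Y'^2,$ where
$$a_{11}=\Phi_{SS},\qquad a_{12}=\Phi_{SY}+\frac{\Phi_S}{Y},\qquad
a_{22}=\Phi_{YY}+\frac{2\Phi_Y}{Y}-2\Phi_S.$$
For the directions $\partial_v$ and $\partial_u$ the vector $(S',Y')$
is a positive multiple of $(1,0)$ and of $(Y^2-X^2,-Y)$ respectively.
So we have to show that
\begin{equation}
a_{11}>0,\qquad(Y^2-X^2)a_{11}\ge Ya_{12},\qquad
a_{22}>a_{12}^2/a_{11}.
\end{equation}
Introduce the functions
$$j(X)=\frac{\sin X}{X},\qquad
\mu(X)=\frac{\sin X-X\cos X}{X^3}=\int_0^1r^2j(rX)\,dr.$$
We have $\partial_S\cos kX=-\frac{k^2}{2}j(kX)$ and
$\partial_S^2\cos kX=\frac{k^4}{4}\mu(kX).$ Hence (5) yields
\begin{align*}
a_{11}&=\sum_{k\ge1}b_kq^kk^4\mu(kX),\\
a_{12}&=2\sum_{k\ge1}b_kq^kk^2\Bigl(k-\frac1Y\Bigr)j(kX),\\
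a_{22}&=\frac{Y-3}{3Y^2}+4\sum_{k\ge1}b_kq^k
\Bigl[\Bigl(k^2-\frac{2k}{Y}\Bigr)\cos kX+k^2j(kX)\Bigr].
\end{align*}

\par {\bf 2.5} We now check that the terms with $k=1$ dominate. Since
$b_k\le(k+1)/2,$
$$\sum_{k\ge2}k^4b_kq^{k-1}\le\frac{24}{230}+\frac{162}{230^2}
+\frac{640}{230^3}+\dots<0.108.$$
With $k^3$ or $k^2$ in place of $k^4$ the sum is therefore less than
$0.054$ or $0.027$ respectively. On $[0,\pi]$ the functions $j$ and
$\mu$ are nonnegative and decreasing, and $\mu(\pi)=\pi^{-2}.$ For
$\tau\ge\pi$ we have
$|\mu(\tau)|\le\sqrt{1+\tau^2}/\tau^3<1.05\,\pi^{-2}.$ It follows that
$|\mu(kX)|\le1.05\,\mu(X).$ Also $|j(kX)|\le j(X),$ because
$|\sin kX|\le k\sin X,$ and $k-1/Y\le1.23\,k(1-1/Y).$ Writing $j,\mu$
for $j(X),\mu(X),$ we obtain
\begin{equation}
a_{11}\ge0.88\,q\mu,\qquad
|a_{12}|\le2.14\,q\Bigl(1-\frac1Y\Bigr)j,
\end{equation}
\begin{equation}
a_{22}\ge4q\Bigl[\Psi(Y)+\Bigl(1-\frac2Y\Bigr)\cos X+j-0.06\Bigr],
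\qquad\Psi(Y)=\frac{(Y-3)e^Y}{12Y^2}.
\end{equation}
The first inequality in (7) is now clear.

\par For the second, use the expansion
$$\frac{3\mu}{j}=\frac{3(1-X\cot X)}{X^2}
=\sum_{m\ge0}\frac{6\zeta(2m+2)}{\pi^{2m+2}}X^{2m},\qquad 0\le X<\pi.$$
The constant term is $1,$ and the other coefficients exceed
$(2\pi^2)^{-m}.$ Hence
\begin{equation}
3\mu\Bigl(1-\frac{X^2}{2\pi^2}\Bigr)\ge j\qquad\mbox{on }[0,\pi].
\end{equation}
The ratio $(Y^2-X^2)/(Y-1)$ increases with $Y.$ Evaluating it on the
arc $X^2+Y^2=4\pi^2,$ we see that it is at least
$(4\pi^2-2X^2)/(2\pi-1).$ Together with (10) this gives
$$(Y^2-X^2)\mu\ge\frac{4\pi^2}{3(2\pi-1)}(Y-1)j\ge2.49\,(Y-1)j.$$
Since $0.88\cdot2.49>2.14,$ the second inequality in (7) follows from
(8).

\par For the third, note that (8) and $j\le3\mu$ give
$a_{12}^2/a_{11}\le4q\cdot3.91\,(1-1/Y)^2j.$ By (9) it is enough to
show that
\begin{equation}
\Psi(Y)>\Bigl[3.91\Bigl(1-\frac1Y\Bigr)^2-1\Bigr]j
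-\Bigl(1-\frac2Y\Bigr)\cos X+0.06.
\end{equation}
For $Y\ge\pi\sqrt3$ we have $\Psi'/\Psi>1-2/Y>0.6$ and
$\Psi\ge\Psi(\pi\sqrt3)>1.58.$ So $\Psi'>0.9,$ whereas the
$Y$-derivative of the right hand side of (11) is at most
$10/Y^2<0.4.$ Thus it suffices to check (11) on the arc
$X^2+Y^2=4\pi^2.$ There $Y\le2\pi,$ so the right hand side is at most
$1.77j+0.75.$ If $X\le2,$ then $Y>5.95,$ and
$\Psi>2.6>1.77+0.75.$ If $X\ge2,$ then $j<0.46,$ and
$1.77j+0.75<1.57<\Psi.$ This proves (7), and with it the statement of
2.4.

\par {\bf 2.6} We also need the restriction of $w$ to the side
$v=V(u).$ For $u\le u_*$ let $w_0(u)=\Phi(\frac12+\frac iu).$ On this
side $\Phi_s=0,$ and so
\begin{equation}
w=w_0,\qquad w_u=w_0',\qquad w_v=0\qquad\mbox{when }v=V(u).
\end{equation}
Moreover $w_0'(u_*)=0,$ since $d\Phi=0$ at $\omega.$ Next,
$w_0''=y^4(\Phi_{yy}+2\Phi_y/y)$ is a positive multiple of $a_{22},$
and $\Phi_{xx}=2\Phi_s+4s\Phi_{ss}=\Phi_{ss}$ is a positive multiple
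of $a_{11}.$ Consequently
\begin{equation}
w_0''>0,\qquad
u^2w_0''+2uw_0'=y^2\Phi_{yy}=1-y^2\Phi_{xx}<1.
\end{equation}

\section{Proof of lemma 1.3}

\par {\bf 3.1} The preimages of the cusps $C_i$ form an infinite family
of horoballs in $\mathbb{H}^n$ with disjoint interiors. Only finitely
many of them meet any given compact set. So at each point we can list
the values of their functions $u_B$ in increasing order,
$u_1\le u_2\le u_3\le\dots,$ and each $u_k$ is continuous. Define
$$F=\begin{cases}
w(u_1,u_2)&\mbox{if }u_2\le V(u_1),\\
w_0(u_1)&\mbox{if }u_1\le u_*\mbox{ and }u_2\ge V(u_1),\\
\Phi(\omega)&\mbox{if }u_1\ge u_*.
\end{cases}$$
In the first case $u_1\le u_*$ and $(u_1,u_2)\in\Omega.$ The formulas
agree where they overlap, by (12). The function $F$ is invariant under
the deck group, so it descends to $N.$ The main step is the following
statement.

\par {\it The function $F$ is locally of class $C^{1,1},$ and at almost
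every point $\tr_P\nabla^2F\le1$ for all two-planes $P.$}

\par {\bf 3.2} Consider the closed sets
$$E_{BB'}=\{u_B=u_1,\ u_{B'}=u_2\le V(u_1)\}\quad(B\ne B'),$$
$$E_B=\{u_B=u_1\le u_*,\ u_2\ge V(u_1)\},\qquad
E_0=\{u_1\ge u_*\}.$$
They form a locally finite cover of $\mathbb{H}^n.$ On them $F$ agrees
with the smooth functions $w(u_B,u_{B'}),$ $w_0(u_B)$ and
$\Phi(\omega)$ respectively. We check that at a point belonging to
several of these sets, the corresponding functions have the same
differential.

\par If $u_1>u_*,$ the point lies only in $E_0.$ If $u_1=u_*,$ all the
differentials vanish, by (12) and $w_0'(u_*)=0.$ If $u_1<u_*$ and
$u_2\ge V(u_1),$ then $u_2>u_1,$ so the nearest horoball $B$ is unique.
The point can then lie in some $E_{BB'}$ only if $u_2=V(u_1),$ and by
(12) all the differentials equal $w_0'\,du_B.$ Finally, if
$u_2<V(u_1),$ then $u_3>u_2$ by 2.2. So the unordered pair $\{B,B'\}$
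is unique, and its two orderings give the same function because $w$ is
symmetric.

\par Every point sufficiently close to a given point $p$ lies in one of
the sets that contain $p.$ It follows that $F$ is differentiable at
$p,$ and that $dF$ satisfies a pointwise lipschitz bound at $p$ with a
locally uniform constant. Hence $F$ is locally $C^{1,1}.$ At almost
every point of each of our sets, $\nabla^2F$ equals the hessian of the
corresponding smooth function.

\par {\bf 3.3} Consider a point of $E_{BB'},$ and write
$u=u_B,\ v=u_{B'}.$ By (3),
$$\nabla^2\bigl(w(u,v)\bigr)=Q+(uw_u+vw_v)\,g,\qquad
Q=w_{uu}\,du^2+2w_{uv}\,du\,dv+w_{vv}\,dv^2.$$
By 2.4 the form $Q$ is nonnegative, so its trace on a two-plane does not
exceed its full trace. Using (3), (4), $w_{uv}\ge0,$ $\la\ge1$ and
(6), we get
$$\tr_P\nabla^2\bigl(w(u,v)\bigr)\le
u^2w_{uu}+2(uv-2\la)w_{uv}+v^2w_{vv}+2(uw_u+vw_v)\le1.$$
At a point of $E_B$ the same reasoning and (13) give
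$$\tr_P\nabla^2\bigl(w_0(u)\bigr)\le u^2w_0''+2uw_0'<1.$$
On $E_0$ the function is constant. This proves the statement of 3.1.

\par {\bf 3.4} It remains to make $F$ depend only on $y$ far out in the
cusps, and to smooth it. Let $\xi>0.$ In a cusp put
$$F_0=\frac{\pi}{3}y-\log y=\frac{\pi}{3u}+\log u.$$
For $y\ge1$ this is a convex function of $u=1/y,$ and
$u^2F_0''+2uF_0'=1.$ Hence $\tr_P\nabla^2F_0\le1,$ as in 3.3. Inside
the cusp $u_1=1/y,$ and by (5)
$$R:=F-F_0=4\sum_{k\ge1}b_ke^{-2\pi ky}\cos2\pi k\sqrt s,\qquad
s=\min\Bigl(\frac14,\ yu_2-y^2\Bigr).$$
The series and its first derivatives in $s\in[0,\frac14]$ and $y$ are
$O(e^{-2\pi y}).$ Where $s<\frac14$ we have $u_2\le y+\frac{1}{4y},$ so
(3) gives $|\nabla s|\le\co\cdot y^2$ almost everywhere. Thus
$$|R|+|\nabla R|\le\co\cdot y^2e^{-2\pi y}.$$
Let $\chi=\chi_0(\log y-\Lambda),$ where
$\chi_0:\mathbb{R}\to[0,1]$ is a fixed smooth function equal to $1$ on
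$(-\infty,0]$ and to $0$ on $[1,\infty).$ The gradient and hessian of
$\chi$ are bounded independently of $\Lambda.$ Let $F_1=F_0+\chi R$ in
the cusps and $F_1=F$ elsewhere. In the cusps
$$\nabla^2F_1=\chi\nabla^2F+(1-\chi)\nabla^2F_0
+d\chi\otimes dR+dR\otimes d\chi+R\nabla^2\chi.$$
For large $\Lambda$ we therefore have $\tr_P\nabla^2F_1\le1+\xi$
almost everywhere on $N.$ Outside a compact set $F_1$ equals $F_0,$ and
in particular is smooth there.

\par {\bf 3.5} Cover that compact set by finitely many relatively
compact charts. Mollify $F_1$ in each chart, and patch the results
with each other and with $F_1$ by a fixed partition of unity (cf.
[G-W]). We obtain a smooth function $F_2,$ equal to $F_0$ outside a
larger compact set. Since $F_1$ is $C^{1,1},$ the hessian of a
mollification at a point is an average of the hessians of $F_1$ at
nearby points, up to an error that tends to zero uniformly with the
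mollification radius. The terms containing derivatives of the partition
of unity also tend to zero, because the mollifications converge to
$F_1$ in $C^1.$ An upper bound on the traces over all two-planes is a
convex condition on the hessian, and it depends continuously on the
metric. Hence $\tr_P\nabla^2F_2\le1+2\xi$ everywhere if the radius is
small enough.

\par Finally, choose $\xi$ so that $(1-\delta)(1+2\xi)<1.$ Then
$W=(1-\delta)F_2$ has the properties stated in lemma 1.3.

\section*{References}

\par [A] I.Agol Bounds on exceptional Dehn filling. Geom. Topol. 4
(2000), 431-449.
\par [An] M.T.Anderson Dehn filling and Einstein metrics in higher
dimensions. Jour. Diff. Geom. 73 (2006), 219-261.
\par [Ap] T.M.Apostol Modular functions and Dirichlet series in number
theory. 2nd ed., Springer, 1990.
\par [B] K.B\"or\"oczky Packing of spheres in spaces of constant
curvature. Acta Math. Acad. Sci. Hungar. 32 (1978), 243-261.
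\par [B-H] S.A.Bleiler, C.D.Hodgson Spherical space forms and Dehn
filling. Topology 35 (1996), 809-833.
\par [F-M] K.Fujiwara, J.F.Manning CAT(0) and CAT($-1$) fillings of
hyperbolic manifolds. Jour. Diff. Geom. 85 (2010), 229-269.
\par [G-W] R.E.Greene, H.Wu $C^\infty$ approximations of convex,
subharmonic, and plurisubharmonic functions. Ann. Sci. \'Ecole Norm.
Sup. 12 (1979), 47-84.
\par [H] R.S.Hamilton Non-singular solutions of the Ricci flow on
three-manifolds. Commun. Anal. Geom. 7 (1999), 695-729.
\par [L] M.Lackenby Word hyperbolic Dehn surgery. Invent. Math. 140
(2000), 243-282.
\par [P] G.Perelman Finite extinction time for the solutions to the
Ricci flow on certain three-manifolds. arXiv:math.DG/0307245
\par [S] V.Schroeder A cusp closing theorem. Proc. Amer. Math. Soc. 106
(1989), 797-802.

\end{document}
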